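\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\w}{\mathsf{w}}
\newcommand{\muf}{\mu^{\mathrm{f}}}
\newcommand{\muw}{\mu^{\mathrm{w}}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dist}{dist}
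\DeclareMathOperator{\Span}{span}

\title[Continuity of the Higgs Transition]{Continuity of the Higgs Transition in \\ the Ising Lattice Higgs Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Ising lattice Higgs model is a $\Z_2$ gauge theory on $\Z^d$ coupled to $\Z_2$ matter. It has been predicted since the 1970s that the Ising critical point on the boundary of its phase diagram extends to a line of continuous phase transitions. We prove this for every $d\geq 3$. At each sufficiently weak gauge coupling the Higgs transition has no latent heat, the order parameter vanishes continuously, the susceptibility diverges, and the mass gap closes. By duality, the deconfinement transition on $\Z^3$ remains continuous in the presence of weakly coupled matter. The main tool is an inequality for percolation with random parity constraints, which we derive from the theory of Lorentzian polynomials.
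\end{abstract}
\maketitle

\section{Introduction}

The Ising lattice Higgs model is the simplest lattice gauge theory with matter, and is the Euclidean counterpart of the toric code in a magnetic field. It has a plaquette parameter $\beta$ and an edge parameter $\kappa$, and reduces to the Ising model when $\beta=\infty$. Wegner~\cite{Weg71} and Fradkin and Shenker~\cite{FS79} argued that the Ising critical point is the end of a line of continuous transitions between the free phase and the Higgs phase. In three dimensions, duality produces a second line, along which the deconfinement transition should be continuous. These two lines are the basic features of the phase diagram found in simulations~\cite{JSJ80,TKPS10,SSN21}. Their continuity is not automatic: for the gauge group $U(1)$, arbitrarily weak gauge fluctuations can be expected to make a transition first order~\cite{HLM74}.

Rigorous work on the phase diagram has concerned the interiors of the phases~\cite{OS78,FS79,MM79,FM83,For24}. Most recently, Eldridge, Forsstr\"om and Schweinhart~\cite{EFS26} represented Potts lattice Higgs models by \emph{coupled plaquette percolation} (CPP), and used it to show that the Marcu--Fredenhagen ratio behaves differently in different extreme regimes. Such results imply that a transition takes place, but say nothing about its order. For the Ising model itself, continuity was proved in~\cite{AF86} for $d\geq 4$, and by Aizenman, Duminil-Copin and Sidoravicius~\cite{ADS15} for $d=3$. Weak perturbations of the planar Ising model can be treated using its exact solution (see, e.g.,~\cite{GGM12}), and the Lee--Yang theorem survives weak four-spin interactions~\cite{LR11}, but neither method gives the order of a transition in three dimensions.

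In this paper, we prove that the Higgs transition is continuous for all large $\beta$ and all $d\geq 3$. The difficulty is that the proof in~\cite{ADS15} relies on the double random current being a bond percolation, in which sources are joined in pairs by paths. A gauge field destroys this property. Each vortex imposes a parity constraint on the paths that link it, so a family of paths may be allowed although none of its members is. Strong constraints of this kind can cause first order transitions. Here they are rare, but they cannot be removed by local surgery: a vortex of diameter $L$ has probability of order $e^{-\beta L^{d-2}}$, while it constrains $L^{d-1}$ edges. Our main tool is a \emph{pairing inequality}, which shows that the paths still behave on average as if they were unconstrained. It requires only that any \emph{two} paths through a vortex can be joined at a cost small compared with that of the vortex.

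\subsection{Definitions and Notation}\label{sec:defs}

Fix $d\geq 3$. Chains and cochains have coefficients in $\Z_2$ and are identified with their supports, and chains are finite. We write $\partial$ and $\delta$ for the boundary and coboundary maps, and $\Lambda_n=[-n,n]^d$. Distances are taken in the supremum norm. The positive constants $c,C$ depend only on $d$ unless stated otherwise.

\begin{definition}[Ising Lattice Higgs Model]
Let $\beta,\kappa>0$ and let $\Lambda$ be a cube. The free measure is the Gibbs measure on $C^1(\Lambda;\Z_2)$ with Hamiltonian
\[
-\beta\sum_{\text{plaquettes }\sigma}\one[\delta f(\sigma)=0]-\kappa\sum_{\text{edges }e}\one[f(e)=0].
\]
The wired measure is obtained by conditioning $f$ to vanish on $\partial\Lambda$. Their infinite volume limits are $\muf_{\beta,\kappa}$ and $\muw_{\beta,\kappa}$. The Wilson line variable of a $1$-chain $\gamma$ is $W_\gamma=(-1)^{f(\gamma)}$.
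\end{definition}

This is the model of~\cite{EFS26} with $q=2$, $i=1$, $\beta_2=\beta$ and $\beta_1=\kappa$. We denote by $\kappa_I$ the critical point of the Ising model obtained at $\beta=\infty$.

Given $f$, independently open each edge with $f(e)=0$ with probability $1-e^{-\kappa}$, and each plaquette with $\delta f(\sigma)=0$ with probability $1-e^{-\beta}$. The open cells form the CPP. We write $\omega$ for the set of open edges and $Q$ for the set of \emph{closed} plaquettes, so that $\delta f\subset Q$. Let $\PP$ be the law of $(f,\omega,Q)$ when $f\sim\muw_{\beta,\kappa}$.

Two plaquettes are adjacent if they lie in a common $3$-cell. A \emph{polymer} is a finite, nonempty, connected set $Y$ of plaquettes, and its \emph{hull} $H(Y)$ is the smallest box containing it. A set of vertices is \emph{clear} for $Q$ if it avoids the hulls of all clusters of $Q$. If $z\subset Q$ is a $2$-cocycle and $\partial\gamma$ is clear, then the linking number $\lk(z,\gamma)\in\Z_2$ is well defined for large $\beta$ (see Section~\ref{sec:fill}).

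\begin{definition}[Patched Higgs Field]
The patched Higgs field $s\colon\Z^d\to\{0,\pm1\}$ is defined, up to a global sign, as follows. If $x$ is not clear, then $s_x=0$. If $x$ and $y$ are clear, then
\[
s_xs_y=(-1)^{\lk(\delta f,\gamma)}\,W_\gamma\qquad\text{for any path $\gamma$ from $x$ to $y$.}
\]
We write $G(x)=\E[s_0s_x]$, and $s_A=\prod_{x\in A}s_x$ for a set $A$ of even cardinality.
\end{definition}

Thus $s_xs_y$ is a Wilson line corrected for the vortices that link it. It is a version of the order parameter of Somoza, Serna and Nahum~\cite{SSN21,SSN24}, which is related to the minimal gauge of~\cite{FS79}. At $\beta=\infty$ it is the Ising spin field.

\begin{definition}[Order Parameter, Susceptibility and Mass Gap]
Let $S_n=|\Lambda_n|^{-2}\sum_{x,y\in\Lambda_n}G(x-y)$, and set
\[
m=\lim_{n\to\infty}\sqrt{S_n},\qquad \chi=\sum_{x\in\Z^d}G(x),\qquad \kappa_c(\beta)=\inf\{\kappa: m(\beta,\kappa)>0\}.
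\]
The mass gap $\Delta$ is the supremum of all $r\geq 0$ such that, for any two local functions of $f$, the covariance under $\muw_{\beta,\kappa}$ of the first and the translate of the second by $ne_1$ is $O(e^{-rn})$.
\end{definition}

The limit defining $m$ exists because $G$ is positive definite.

\subsection{Main Results}

\begin{theorem}\label{thm:main}
For every $d\geq 3$ there is a $\beta_0<\infty$ such that the following holds. For $\beta\geq\beta_0$ we have $\kappa_I\leq\kappa_c(\beta)<\infty$, and $\kappa_c(\beta)\to\kappa_I$ as $\beta\to\infty$. For every $\beta\geq\beta_0$, the transition at $\kappa_c=\kappa_c(\beta)$ is continuous in each of the following senses.
\begin{enumerate}
\item We have $\muf_{\beta,\kappa_c}=\muw_{\beta,\kappa_c}$. At the point $(\beta,\kappa_c)$ the pressure is differentiable and every Wilson line expectation is continuous.
\item We have $m(\beta,\kappa_c)=0$, and $m(\beta,\kappa)\to0$ as $\kappa\downarrow\kappa_c$.
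\item We have $\chi(\beta,\kappa_c)=\infty$ and $\Delta(\beta,\kappa_c)=0$. For $\kappa<\kappa_c$,
\[
\chi(\beta,\kappa)\geq\frac{c}{\kappa_c-\kappa}\qquad\text{and}\qquad\min\{\Delta(\beta,\kappa),1\}\leq C(\kappa_c-\kappa)^{1/d}.
\]
\end{enumerate}
\end{theorem}

The equality of the two states and the vanishing of the mass gap are statements about local gauge invariant observables. So the existence of these critical points does not depend on our choice of order parameter.

When $d=3$, define dual parameters by $(e^{\beta}-1)(e^{\kappa^\bullet}-1)=(e^{\kappa}-1)(e^{\beta^\bullet}-1)=2$. The order parameter for confinement is $m^\bullet(\beta,\kappa)=m(\beta^\bullet,\kappa^\bullet)$, which measures the condensation of vortices.

\begin{corollary}\label{cor:dual}
Let $d=3$. For every sufficiently small $\kappa>0$ there is a $\beta_c(\kappa)\in(0,\infty)$ such that $m^\bullet(\beta,\kappa)>0$ if and only if $\beta<\beta_c(\kappa)$. At $\beta_c(\kappa)$ the function $m^\bullet(\cdot,\kappa)$ is continuous and the pressure is differentiable. As $\kappa\to0$, $\beta_c(\kappa)$ tends to the critical point of pure Ising lattice gauge theory.
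\end{corollary}

We do not prove that the transition is sharp, meaning that $G$ decays exponentially for all $\kappa<\kappa_c$. Nor do we identify $\kappa_c$ with the threshold of the Marcu--Fredenhagen ratio, or show that the critical exponents are those of the Ising model.

The proof of Theorem~\ref{thm:main} has two main ingredients. The first concerns arbitrary finite graphs.

\begin{definition}[Random Network]\label{def:network}
Let $\Gamma$ be a finite graph in which every vertex has degree one or even degree. Let $T$ be the set of vertices of degree one, called \emph{terminals}. Fix disjoint nonempty sets $h$ of vertices of degree two. These sets are called \emph{hubs} and their elements \emph{ports}.

Each port of $h$ is open with probability $a_h>0$. Each hub $h$ carries a random subspace $L_h\subset\Z_2^{2|h|}$, indexed by the half-edges at its ports, which contains the all-one vector. All these choices are independent. For each hub, merge its open ports into a single vertex. A set of edges $\xi$ is \emph{admissible} if it has even degree at every non-terminal vertex of the resulting graph, and its restriction to the half-edges of each hub $h$ lies in $L_h$. Let $U\subset\Z_2^T$ be the space of boundaries of admissible sets.
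\end{definition}

Without the constraints $L_h$, the terminals are joined in pairs by trails, and so $\dim U\geq|T|/2$. The constraints can reduce $\dim U$ to one.

\begin{theorem}[Pairing Inequality]\label{thm:pair}
Suppose that every hub satisfies
\[
\E\bigl[2^{\codim L_h};\ \codim L_h>0\bigr]\leq\frac{a_h^2}{400|h|}.
\]
Then $\E\dim U\geq|T|/2$.
\end{theorem}

For hubs of bounded size, a statement of this kind can be obtained from the windable functions of McQuillan~\cite{McQ13}. It is essential for us that the hypothesis involves $a_h^2$, rather than the probability $a_h^{|h|}$ that all ports are open.

The second ingredient replaces the infrared bound. The patched field is not local, and Gaussian domination does not apply to it.

\begin{theorem}[Infrared Bound]\label{thm:ir}
If $\beta$ is large enough, depending only on $d$, then $S_n\leq m^2+Cn^{-1/2}$ for all $\kappa>0$ and $n\geq1$.
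\end{theorem}

The paper is organized as follows. Section~\ref{sec:back} collects background material. Theorem~\ref{thm:pair} is proved in Section~\ref{sec:pair}, where it is also transferred to the lattice. Section~\ref{sec:switch} gives a switching lemma for the patched field, and Section~\ref{sec:ir} proves Theorem~\ref{thm:ir}. Theorem~\ref{thm:main} and Corollary~\ref{cor:dual} are proved in Section~\ref{sec:main}.

\section{Topological and Probabilistic Techniques}\label{sec:back}

Throughout, we write
\[
K=e^\beta-1,\qquad \varepsilon=12/K,\qquad t=\tanh(\kappa/2),
\]
and assume that $\varepsilon$ is sufficiently small in terms of $d$.

\subsection{Polymers and Fillings}\label{sec:fill}

At most $C^n$ polymers of size $n$ contain a given plaquette, and each has diameter at most $Cn$. Hence, for every vertex $x$, every $n\geq1$ and all small $r>0$,
\begin{equation}\label{eq:poly}
\sum_{Y:\ \dist(x,H(Y))\leq2,\ |Y|\geq n}r^{|Y|}\leq(Cr)^n.
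\end{equation}

Let $H^+$ be the box obtained by enlarging $H=H(Y)$ by one in every direction. The cochains supported on cells that meet $H$ form the cochain complex of the pair $(H^+,\partial H^+)$, whose cohomology vanishes below degree $d$. So every $2$-cocycle $z\subset Y$ has a \emph{filling}, that is, a $1$-cochain $a$ supported on edges that meet $H$ with $\delta a=z$. Two fillings differ by $\delta\psi$ for some $\psi\subset H$. If $\partial\gamma$ avoids $H$, then $\lk(z,\gamma)=a(\gamma)$ therefore does not depend on the filling. Choose the fillings linearly in $z$, and let $\cA(Y)$ be the space that they form. Then $\dim\cA(Y)\leq|Y|$.

The restriction of a cocycle $z\subset Q$ to a cluster of $Q$ is a cocycle, and we define $\lk(z,\gamma)$ by summing over clusters. The result is unchanged if $Q$ is replaced by a larger set for which $\partial\gamma$ is clear. By~\eqref{eq:poly} and~\eqref{eq:peierls} below, almost surely all clusters are finite and each vertex lies in finitely many hulls. Subtracting from $f$ the fillings of $\delta f$ on all clusters leaves a coboundary $\delta\phi$, and $s_x=(-1)^{\phi(x)}$ at clear vertices. Thus $s$ is well defined.

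\subsection{Monotonicity and Finite Volume Measures}

By the Griffiths inequalities, $0<\muf_{\beta,\kappa}(W_\gamma)\leq\muw_{\beta,\kappa}(W_\gamma)$. Both expectations are nondecreasing in $(\beta,\kappa)$. The first is lower semicontinuous and the second is upper semicontinuous. For fixed $\beta$, call $\kappa$ \emph{regular} if $\muf_{\beta,\kappa}=\muw_{\beta,\kappa}$.

\begin{lemma}\label{lem:regular}
If $\muf(W_e)=\muw(W_e)$ for an edge $e$, then $\kappa$ is regular. All but countably many $\kappa$ are regular. At a regular point, all Wilson line expectations are continuous and the pressure is differentiable.
\end{lemma}

\begin{proof}
An inequality of Lebowitz~\cite{Leb77} for general ferromagnets states that
\[
\muw(W_e)-\muf(W_e)\geq\bigl|\muw(W_\gamma)\muf(W_{\gamma+e})-\muf(W_\gamma)\muw(W_{\gamma+e})\bigr|.
\]
The first claim follows by symmetry and induction on $|\gamma|$. The one-sided partial derivatives of the pressure are the free and wired energy densities. So the other claims follow from convexity of the pressure and from semicontinuity.
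\end{proof}

Let $\Lambda$ be a cube with edge set $E$, and let $\Pi$ be a finite set of plaquettes containing those of $\Lambda$. Let $\PP_{\Lambda,\Pi}$ be the law of $(f,\omega,Q)$ for the free model on a much larger cube, with $\kappa$ replaced by $0$ outside $E$ and $\beta$ replaced by $\infty$ outside $\Pi$. Thus $\omega\subset E$ and $Q\subset\Pi$.

We use the following facts from~\cite[Theorems 5, 11 and 13]{EFS26}, whose proofs allow the parameters to vary from cell to cell. Given $(\omega,Q)$, the field $f$ is uniform among the cochains with $f|_\omega=0$ and $\delta f\subset Q$. The open cells are positively associated, and are stochastically increasing in every parameter. Finally, $Q$ is dominated by Bernoulli percolation of density $2/(2+K)$. In particular,
\begin{equation}\label{eq:peierls}
\PP_{\Lambda,\Pi}(X\subset Q)\leq\varepsilon^{|X|}\qquad\text{and}\qquad\PP(X\subset Q)\leq\varepsilon^{|X|}.
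\end{equation}

For an even set $A\subset\Lambda$, let $\cC_A$ be the event that $A$ is clear and that there is a $\xi\subset\omega$ with $\partial\xi=A$ and $\lk(z,\xi)=0$ for all cocycles $z\subset Q$. This event is increasing in the open cells. Write $\tau_{\Lambda,\Pi}(x,y)=\PP_{\Lambda,\Pi}(\cC_{x+y})$, so that $\tau_{\Lambda,\Pi}(x,x)=1$.

\begin{lemma}\label{lem:G}
We have $\E_{\Lambda,\Pi}[s_A\mid\omega,Q]=\one_{\cC_A}$. Moreover, the following hold.
\begin{enumerate}
\item Let $\kappa$ be regular and fix $x-y\neq0$. Then $\tau_{\Lambda,\Pi}(x,y)\to G(x-y)$ as $\dist(x,\partial\Lambda)\to\infty$, uniformly in $\Pi$. For fixed $\Lambda$, we have $\limsup_\Pi\tau_{\Lambda,\Pi}(x,y)\leq G(x-y)$ along the plaquette sets of the cubes $\Lambda_N$.
\item The function $G$ is nonnegative, nondecreasing in $\kappa$, and continuous at regular $\kappa$.
\item We have $\E[s_{A+A'}]\geq\E[s_A]\,\E[s_{A'}]$.
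\end{enumerate}
\end{lemma}

\begin{proof}
If $A$ is clear, then $s_A$ is a character of the group $\{f:\delta f\subset Q\}$. Its mean over the subgroup $\{f|_\omega=0\}$ is one if it equals $W_\xi$ for some $\xi\subset\omega$, and zero otherwise. Testing $s_A=W_\xi$ on coboundaries gives $\partial\xi=A$. The identity then says exactly that $\xi$ links no cocycle in $Q$. This proves the first assertion.

By~\eqref{eq:poly} and~\eqref{eq:peierls}, $s_A$ can be approximated in $L^1$ by local functions of $(f,Q)$, uniformly over all of our measures. So its expectation is continuous under local convergence of the law of $f$. Wilson line expectations under $\PP_{\Lambda,\Pi}$ lie between the free and wired ones in any smaller cube. This gives the convergence in (1). The bound in (1) follows because $\tau_{\Lambda,\Pi}$ is increasing in $\Lambda$. At regular $\kappa$, (2) and (3) follow from monotonicity and positive association, since $\cC_A\cap\cC_{A'}\subset\cC_{A+A'}$. They extend to all $\kappa$ by right continuity of $\muw$.
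\end{proof}

The weight of an edge is proportional to $1+tW_e$. Expand the product of these weights, write $f$ as a sum of fillings and $\delta\phi$, and sum over $\phi$. If $A$ is clear for $X\subset\Pi$, this gives
\begin{equation}\label{eq:loop}
\E_{\Lambda,\Pi}[s_A;\,Q=X]=\frac{K^{-|X|}}{Z(t)}\sum_{\eta\subset E:\ \partial\eta=A}t^{|\eta|}\sum_{\text{cocycles }z\subset X}(-1)^{\lk(z,\eta)}.
\end{equation}
The normalizing constant satisfies
\begin{equation}\label{eq:energy}
t\frac{d}{dt}\log Z(t)=\sum_{e\in E}\E_{\Lambda,\Pi}\Bigl[\frac{tW_e}{1+tW_e}\Bigr]=\sum_{e\in E}\frac{t\,(\E_{\Lambda,\Pi}W_e-t)}{1-t^2}.
\end{equation}

\subsection{Lorentzian Polynomials}

Lorentzian polynomials are a class of homogeneous polynomials with nonnegative coefficients, developed by Br\"and\'en and Huh~\cite{BH20} and, under the name completely log-concave, by Anari, Liu, Oveis Gharan and Vinzant~\cite{ALOV24}. We include the zero polynomial, and need only three facts from~\cite[Section 2]{BH20}.
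\begin{itemize}
\item[(L1)] Let $P=\sum_{|I|=n}c_I\prod_{i\in I}x_i$ with every $c_I>0$. Then $P$ is Lorentzian if $n\leq1$, or if for every $I$ with $|I|=n-2$ the Hessian of $\bigl(\prod_{i\in I}\partial_i\bigr)P$ has at most one positive eigenvalue. In particular, elementary symmetric polynomials are Lorentzian.
\item[(L2)] The class is closed under products, derivatives in nonnegative directions, and linear substitutions with nonnegative coefficients.
\item[(L3)] If $\sum_jc_jx^jy^{r-j}$ is Lorentzian, then the sequence $c_j/\binom rj$ is log-concave and has no internal zeros.
\end{itemize}

\section{The Pairing Inequality}\label{sec:pair}

\subsection{Random Networks}

We first show that the polynomial describing a hub remains Lorentzian under an arbitrary small perturbation of its coefficients.

\begin{lemma}\label{lem:hub}
Let $2n$ variables be divided into pairs $\pi_1,\dots,\pi_n$, and let $0<\lambda\leq\lambda_1,\dots,\lambda_n\leq1$. Put $g(I)=\prod_{j:\,|I\cap\pi_j|\neq1}\lambda_j$. If $1\leq w(I)\leq1+\zeta$ for all $I$, and $(n+1)\zeta\leq\lambda^2$, then $\sum_{|I|=n}w(I)g(I)\prod_{i\in I}x_i$ is Lorentzian.
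\end{lemma}

\begin{proof}
Fix $I$ with $|I|=n-2$. For distinct $i,i'\notin I$, the ratio
\[
\frac{g(I\cup\{i,i'\})\,g(I)}{g(I\cup\{i\})\,g(I\cup\{i'\})}
\]
equals $\lambda_j^2$ if $\{i,i'\}=\pi_j$, and equals one otherwise. So the Hessian in (L1), restricted to the $n+2$ remaining variables, is congruent to $J-B+R$. Here $J$ is the all-one matrix, $B$ is block diagonal with blocks
\[
(1)\qquad\text{and}\qquad\begin{pmatrix}1&1-\lambda_j^2\\1-\lambda_j^2&1\end{pmatrix},
\]
and $R$ has zero diagonal and entries in $[0,\zeta]$. We have $B\succeq\lambda^2$ and $\|R\|\leq(n+1)\zeta$. Hence $J-B+R\preceq J$, and $J$ has one positive eigenvalue.
\end{proof}

Even subgraphs do not have homogeneous generating polynomials, so (L1)--(L3) do not apply to them. To get around this, we add a random Eulerian orientation to an admissible set and condition on the sum.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:pair}}]
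Let $|T|=2r$. After subdividing, we may assume that no edge joins two terminals. Call an orientation \emph{balanced} at a vertex if the in-degree equals the out-degree. By decomposing $\Gamma$ into trails, fix a reference orientation that is balanced at all non-terminal vertices. Identify any orientation $o$ with the set of edges on which it differs from the reference.

For a set $R$ of open ports, let $\Gamma_R$ be the merged graph. Let $O(R)$ be the set of orientations that are balanced at all non-terminal vertices of $\Gamma_R$. Every $o\in O(R)$ has even degree at these vertices. For $L=(L_h)$, let $N(R,L)$ be the space of admissible sets. Put $\alpha_h=a_h/8$. Let $z_h(L')=1$ if $L'$ is the full space, and $z_h(L')=2^{1+\codim L'}\,\PP(L_h=L')$ otherwise. The sum $\zeta_h$ of $z_h$ over proper subspaces is at most $a_h^2/(200|h|)$. Define a probability measure by
\[
\tilde\PP(R,L,\eta,o)\propto\one[\eta\in N(R,L)]\ \one[o\in O(R)]\ \prod_h\alpha_h^{|R\cap h|}z_h(L_h).
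\]

\emph{Step 1: $\E\dim U\geq\tilde\E\dim U$.} A transition system pairs the half-edges at each non-terminal vertex, and so decomposes the edges into trails. Counting the pairs formed by a transition system and an orientation of each of its trails gives the classical identity~\cite{Las83}
\[
|O(R)|\prod_{v\notin T}(\deg v/2)!=\sum_{\text{transition systems of }\Gamma_R}2^{\#\text{trails}}.
\]
Merge a further port into a vertex of degree $2j$. Each old transition system gives rise to itself and to $2j$ rewirings, each with at most one more trail, and every new system arises in this way once. So $|O|$ is multiplied by at most $(1+4j)/(j+1)\leq4$. Also, $|N|$ is multiplied by at most $2$. Given the rest of $(R,L)$, a port of $h$ is therefore open with $\tilde\PP$-probability at most $8\alpha_h=a_h$. Similarly, $L_h$ equals a given proper subspace $L'$ with conditional probability at least
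\[
z_h(L')\,2^{-\codim L'}/(1+\zeta_h)\geq\PP(L_h=L').
\]
Revealing the coordinates one at a time, we can couple the two laws so that the $\tilde\PP$-configuration has fewer open ports and smaller subspaces. The claim follows.

\emph{Step 2: conditioning on $\xi=\eta+o$.} Fix a value of $\xi$ of positive probability, and sum over $R$ and $L$ to find the conditional weight of $o$. The orientation must be balanced at each vertex that is neither a port nor a terminal. Exactly $|h|$ of the half-edges of each hub $h$ must point inward. A port must be open if $\xi$ has odd degree there or if $o$ is unbalanced there, and is otherwise unrestricted. So, up to a constant, the hub $h$ contributes the factor
\[
\Bigl(\sum_{L'}z_h(L')\,\one[(\xi+o)|_h\in L']\Bigr)\prod_{v\in h:\ o\text{ is unbalanced at }v}\lambda_v .
\]
Here $\lambda_v=1$ if $\xi$ has odd degree at $v$, and $\lambda_v=\alpha_h/(1+\alpha_h)\geq a_h/9$ otherwise. The sum in parentheses lies in $[1,1+\zeta_h]$. All these conditions and factors are invariant under reversing every edge, because each $L'$ contains the all-one vector.

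Assign a variable to each half-edge at a non-terminal vertex, and encode $o$ locally by the product of the variables that point inward. Each hub then contributes a polynomial that is Lorentzian by Lemma~\ref{lem:hub}, since $(|h|+1)\zeta_h\leq a_h^2/100$. Each remaining non-terminal vertex contributes an elementary symmetric polynomial. Take the product of these polynomials. For each edge with two variables $x,x'$, apply $\partial_x+\partial_{x'}$ and then set $x=x'=0$. This keeps exactly the terms in which every edge has one head.

By (L2), the result is Lorentzian. It has degree $r$ and one variable for each terminal. Its coefficient $c(I)$ is proportional to the conditional probability that $I\subset T$ is the set of terminals whose edges point away from them. By the reversal symmetry, $c(I)=c(T\setminus I)$.

\emph{Step 3: conclusion.} Suppose that $c(I)>0$, so that $|I|=r$. Substitute $x$ for the variables in $I$ and $y$ for the others. The two extreme coefficients of the resulting polynomial both equal $c(I)$. By (L3) its $j$-th coefficient is at least $\binom rjc(I)$, and so $c(I)\leq2^{-r}\sum_{I'}c(I')$.

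Given $\xi$, the event $\partial\eta=0$ prescribes $o$ on all terminal edges. Hence $\tilde\PP(\partial\eta=0)\leq2^{-r}$. On the other hand, $\partial\eta$ is uniform on $U$ given $(R,L)$. Therefore $\tilde\E\,2^{-\dim U}\leq2^{-r}$, and Jensen's inequality gives $\tilde\E\dim U\geq r$.
\end{proof}

\subsection{Transfer to the Lattice}

Let $\Lambda$ be a cube with edge set $E$. A \emph{system of constraints} assigns to each polymer $Y$ in a finite family a space $\cB(Y)$ of $1$-cochains, of dimension at most $|Y|$, supported within distance $2$ of $H(Y)$. Given a set of \emph{active} polymers, a chain is \emph{admissible} if it is annihilated by $\cB(Y)$ for every active $Y$.

\begin{prop}\label{prop:lattice}
For each $p\in(0,1/2]$ there is an $\varepsilon_0=\varepsilon_0(p,d)>0$ with the following property. Let $F\subset E$ be a set of edges at mutual distances at least $2$. Let $D\subset E\setminus F$ be annihilated by every space in a system of constraints. Let $\omega$ be the union of $D$ and a Bernoulli$(p)$ subset of $E\setminus F$, and let each $Y$ be active independently with probability at most $\varepsilon_0^{|Y|}$. Then
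\[
U=\{\partial\xi:\ \xi\subset\omega\text{ is admissible and }\partial\xi\subset\partial D\}
\]
satisfies $\E\dim U\geq|\partial D|/2$.
\end{prop}

We use a standard domination argument.

\begin{lemma}\label{lem:dom}
Let subsets $X_j$ of a finite set be chosen independently with probabilities $a_j$, and let $0<b\leq1/2$. If $\sum_{j:\,i\in X_j}a_jb^{-|X_j|}\leq b$ for every $i$, then the union of the chosen sets is dominated by a Bernoulli$(2b)$ set.
\end{lemma}

\begin{proof}
Let $X$ be the union of the chosen sets and an independent Bernoulli$(b)$ set. Define $X^{(j)}$ in the same way, but without $X_j$. For any set $I$,
\[
\PP(j\text{ is chosen},\,X=I)=a_j\PP(X^{(j)}\cup X_j=I),\qquad \PP(X=I)\geq b^{|X_j|}\PP(X^{(j)}\cup X_j=I).
\]
So $j$ is chosen with probability at most $a_jb^{-|X_j|}$ given $X$. It follows that $\PP(i\in X\mid X\setminus\{i\})\leq2b$ for every $i$.
\end{proof}

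\begin{proof}[\textbf{Proof of Proposition~\ref{prop:lattice}}]
We build a random network whose admissible sets map to admissible chains. Since hulls overlap, the hubs are inserted in order of size.

\emph{Step 1: the graph.} For $j\geq1$ and $v\in\Z^d$, the \emph{box} $h=(j,v)$ has scale $j$, core $B_h=10^j(v+[-1,1]^d)$ and enlargement $\hat B_h=10^j(v+[-2,2]^d)$. Assign each polymer $Y$ to a box of the smallest scale $j$ whose core contains the $2$-neighborhood of $H(Y)$. Then $|Y|\geq c10^j$. Keep only the boxes that receive a polymer and whose cores meet $\Lambda$, and order them by nondecreasing scale.

Start with the graph $D$, and attach a pendant edge ending in a terminal to each vertex of $\partial D$. Process the boxes in order. At any stage, each edge $e=(e^-,e^+)$ of $D$ has been subdivided into a path, whose edges we call the \emph{wires} over $e$. The \emph{last} wire is the one at $e^+$. To process $h$, insert one new vertex into every current wire over an edge in $\hat B_h$. These vertices, if there are any, are the ports of the hub $h$. Call the final graph $\Gamma$. An edge lies in at most $5^d$ enlarged boxes of each scale, so a box of scale $j$ has at most $10^{Cj}$ ports.

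Fix a vertex $x_h\in\hat B_h\cap\Lambda$. For each port $v$ of $h$ lying over $e$, choose a path $\gamma_v$ from $e^-$ to $x_h$ in $\hat B_h\cap\Lambda$, of length at most $C10^j$, that uses no edge of $F$. This is possible because an edge of $F$ can be bypassed around a plaquette. For a set $\xi$ of edges of $\Gamma$, define a lattice chain
\[
\pi\xi=\sum_{e\in D}\xi(\text{last wire over }e)\,e+\sum_{\text{ports }v}\deg_\xi(v)\,\gamma_v .
\]
If $\xi$ satisfies the degree conditions of Definition~\ref{def:network}, then only open ports contribute to the second sum, and an even number of them contribute in each hub. Therefore $\partial\pi\xi$ is the subset of $\partial D$ corresponding to the terminals of $\xi$.

\emph{Step 2: the constraints.} Call a box $h$ \emph{undisturbed} if no open port $v$ of scale at least that of $h$ has $\gamma_v$ meeting $\hat B_h$. Let $w$ be a wire over an edge in $\hat B_h$ at the stage just before $h$ is processed. Write $\xi_h(w)$ for the value of $\xi$ on a fixed one of the two half-edges at the port of $h$ inserted into $w$. For a cochain $b$ supported in $B_h$, set
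\[
b_h(\xi)=\sum_{e\in D}b(e)\,\xi_h(w_e)+\sum_vb(\gamma_v)\bigl(\xi_h(w_v)+\xi_h(w_v')\bigr).
\]
Here $w_e$ is the last wire over $e$ at that stage, $v$ runs over the ports of strictly smaller scale for which $\gamma_v$ meets $B_h$, and $w_v,w'_v$ are the two wires at $v$ at that stage. The enlarged box of such a port is contained in $\hat B_h$. So $b_h$ is a well defined linear form on the half-edges of $h$. Its value on the all-one vector is $b(D)$.

If $h$ is undisturbed, then all ports over edges in $\hat B_h$ of scale at least that of $h$ are closed. A set $\xi$ satisfying the degree conditions is then constant along each of the wires $w$, and so
\begin{equation}\label{eq:pull}
b_h(\xi)=b(\pi\xi).
\end{equation}

\emph{Step 3: the coupling.} Open each port of scale $j$ with probability $a_j=\lambda^{10^j}$. The \emph{footprint} of such a port $v$ consists of the edges of $\gamma_v$ and the boxes $h$ of scale at most $j$ for which $\hat B_h$ meets $\gamma_v$. It has at most $C10^j$ elements, and a given edge or box lies in at most $10^{Cj}$ footprints of scale $j$. Choose $\lambda=\lambda(p,d)$ small. By Lemma~\ref{lem:dom}, we can couple the ports with a Bernoulli$(p)$ set of edges of $E\setminus F$ and of boxes that contains the footprints of all open ports. Use its edges to define $\omega$, and call its boxes \emph{muted}. Every box that is not muted is undisturbed.

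Let $\cY_h$ be the set of active polymers assigned to $h$. We realize it as follows. Independently of everything else, sample $\cY'_h$ so that each nonempty value has $1/(1-p)$ times its probability under the law of $\cY_h$. This is possible when $\varepsilon_0$ is small. Put $\cY_h=\emptyset$ if $h$ is muted, and $\cY_h=\cY'_h$ otherwise. Then $\omega$ and the active polymers have the required joint law.

Let $L_h$ be the common kernel of the forms $b_h$ with $b\in\cB(Y)$ and $Y\in\cY'_h$. It contains the all-one vector. For $h$ of scale $j$, \eqref{eq:poly} gives
\[
\E\bigl[2^{\codim L_h};\ \codim L_h>0\bigr]\leq2\Bigl(\prod_{Y\text{ assigned to }h}\bigl(1+(2\varepsilon_0)^{|Y|}\bigr)-1\Bigr)\leq C10^{dj}(C\varepsilon_0)^{c10^j}.
\]
If $\varepsilon_0$ is small, this is at most $a_j^2/(400\cdot10^{Cj})$ for every $j$. So Theorem~\ref{thm:pair} applies to $\Gamma$. By~\eqref{eq:pull}, $\pi$ sends admissible sets of $\Gamma$ to admissible chains in $\omega$ with the corresponding boundaries. This concludes the proof.
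\end{proof}

\section{A Switching Lemma for the Patched Field}\label{sec:switch}

Random current expansions for gauge theories appear in~\cite{Aiz25,FV25}. We need a version that is compatible with the patched field.

Fix $\Lambda$ and $\Pi$, and let $t\geq t'$. Let $\E^{t,t'}$ refer to two independent samples of $\PP_{\Lambda,\Pi}$ with these parameters and the same $\beta$. We mark the second sample by primes. Let $\cK_S$ be the event that the vertex set $S$ is clear for $Q\cup Q'$.

For $D\subset E$, put $\cA_D(Y)=\{a\in\cA(Y):a(D)=0\}$. A \emph{double configuration} is a triple $(D,\omega,\cY)$, where $D,\omega\subset E$ and $\cY$ is the family of clusters of a subset of $\Pi$, each cluster $Y$ being marked with a subspace $\cB_Y\subset\cA_D(Y)$. A chain is \emph{admissible} if all the marks annihilate it. Let $N(\omega,\cY)$ be the number of admissible cycles in $\omega$, and let $\cU$ be the space of boundaries of admissible chains in $\omega$. An edge of $D$ is \emph{frozen} if it lies in no admissible cycle in $\omega$. We also write $\cK_S$ for the event that $S$ avoids the hulls of $\cY$.

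\begin{lemma}[Switching]\label{lem:switch}
There are numbers $\zeta_D(Y,\cB)\geq0$ with $\sum_\cB\zeta_D(Y,\cB)\leq\varepsilon^{|Y|}$ for which the following holds. Let $\pi_D$ be Bernoulli percolation with density $t'/t$ on $D$ and $tt'$ on $E\setminus D$, and define a measure on double configurations by
\[
\w(D,\omega,\cY)=\frac{t^{|D|}\,\pi_D(\omega)\,N(\omega,\cY)}{Z(t)Z(t')}\prod_{Y\in\cY}\zeta_D(Y,\cB_Y).
\]
Then, for even sets $A,A'\subset S\subset\Lambda$,
\begin{equation}\label{eq:switch}
\E^{t,t'}[s_As'_{A'};\cK_S]=\w\bigl(\partial D=A+A',\ A'\in\cU,\ \cK_S\bigr)
\end{equation}
and
\begin{equation}\label{eq:frozen}
\frac{(t\partial_t-t'\partial_{t'})\bigl(Z(t)Z(t')\,\E^{t,t'}[s_A;\cK_A]\bigr)}{Z(t)Z(t')}=\sum_{e\in E}\w\bigl(\partial D=A,\ \cK_A,\ e\in D\text{ is frozen}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Expand both samples by~\eqref{eq:loop}, with chains $\eta$ and $\eta'$, and put $D=\eta+\eta'$. Then
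\[
t^{|\eta|}t'^{|\eta'|}=t^{|D|}\,\pi_D(\eta'\subset\omega).
\]
Given $Q\cup Q'$, the remaining weight factorizes over its clusters $Y$. Represent the two cocycles on $Y$ by $a,a'\in\cA(Y)$. For $\sigma\in Y$, summing over the three ways in which $\sigma$ can belong to $Q\cup Q'$ gives
\[
K^{-2}+K^{-1}\bigl(\one[\delta a(\sigma)=0]+\one[\delta a'(\sigma)=0]\bigr)=K^{-2}+K^{-1}+\frac{(-1)^{a(\partial\sigma)}+(-1)^{a'(\partial\sigma)}}{2K}.
\]
This is at most $3/K$, so the factor of $Y$ is at most $\varepsilon^{|Y|}$ for any $\eta$ and $\eta'$. Expanding the product over $\sigma$, we find that the factor equals
\[
\sum_{\Sigma\subset Y}\frac{(K^{-2}+K^{-1})^{|Y\setminus\Sigma|}}{(2K)^{|\Sigma|}}\sum_{\Sigma'\subset\Sigma}\ \sum_{a,a'\in\cA(Y)}(-1)^{a(\eta+\partial\Sigma+\partial\Sigma')+a'(\eta'+\partial\Sigma')}.
\]
The innermost sum is $|\cA(Y)|^2$ if $\cA(Y)$ annihilates both $D+\partial\Sigma$ and $\eta'+\partial\Sigma'$, and is zero otherwise. Let $\cB^\Sigma=\{a\in\cA(Y):\delta a=0\text{ on }\Sigma\}$. The first condition does not involve $\eta'$, and implies that $\cB^\Sigma\subset\cA_D(Y)$. The second is a linear system for $\Sigma'$. It is solvable exactly when $\cB^\Sigma$ annihilates $\eta'$, and the number of solutions is then independent of $\eta'$. So the factor of $Y$ has the form
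\[
\sum_{\cB\subset\cA_D(Y)}\zeta_D(Y,\cB)\,\one[\cB\text{ annihilates }\eta']
\]
with $\zeta_D\geq0$. Evaluating it at $\eta'=0$ bounds the sum of the coefficients.

It remains to sum over the admissible $\eta'\subset\omega$ with $\partial\eta'=A'$. There are $N(\omega,\cY)\one[A'\in\cU]$ of them, which proves~\eqref{eq:switch}. The derivative in~\eqref{eq:frozen} inserts the factor $|\eta|-|\eta'|=\sum_{e\in D}(-1)^{\eta'(e)}$. Its average over admissible cycles $\eta'\subset\omega$ is the number of frozen edges.
\end{proof}

Opening an edge or deleting a marked polymer cannot decrease $N$. This has two consequences.
\begin{itemize}
\item[(D1)] Condition $\w$ on $D$, on $D\setminus\omega$ and on $\cK_S$. Given everything else, an edge of $E\setminus D$ is open with probability at least $tt'$, and a polymer $Y$ is present with probability at most $\varepsilon^{|Y|}$. So $(\omega,\cY)$ can be coupled to have more open edges and fewer polymers than the product measure with these densities. In the product measure we let an active $Y$ impose all of $\cA_D(Y)$.
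\item[(D2)] Let $\mathcal E$ be an event that is preserved by deleting polymers, and let $u,v$ be vertices. Deleting the polymers whose hulls contain $u$ or $v$, and using~\eqref{eq:poly}, gives $\w(\mathcal E)\leq2\,\w(\mathcal E\cap\cK_{\{u,v\}})$.
\end{itemize}

\section{The Infrared Bound}\label{sec:ir}

We show that $G$ is reflection positive up to exponentially small errors, and then remove the errors by passing to a scaling limit. The use of spectral representations in both coordinate and diagonal directions follows Aizenman and Duminil-Copin~\cite[Section 5.3]{AD21}.

\subsection{Approximate Reflection Positivity}

Let $u$ be a unit vector parallel to some $e_i$ or $e_i\pm e_j$. Let $\theta$ be the reflection in $u^\perp$, and let $\HH$ be the subcomplex of cells contained in $\{x\cdot u\geq0\}$. Since $d\geq3$, there is a coordinate vector $v$ orthogonal to $u$.

The law of $(f,Q)$ is reflection positive: $\E[\Phi\,\overline{\Phi\circ\theta}]\geq0$ for every bounded function $\Phi$ of $(f,Q)|_\HH$. Indeed, the only interactions that cross the mirror come from plaquettes bisected by a diagonal mirror. Such a plaquette has weight $1+K/2+(K/2)W_\gamma W_{\theta\gamma}$ with $\gamma\subset\HH$, which has the standard reflection positive form. Also, $\muw$ maximizes every Wilson line expectation among Gibbs states, so it is extremal and hence mixing. Thus $\PP$ is ergodic under translation by $v$.

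The \emph{folding map} is the identity on $\HH$ and $\theta$ elsewhere. It sends edges to edges. Let $f^+$ be the composition of $f$ with this map, and let $Q^+=(Q\cap\HH)\cup\theta(Q\cap\HH)$. Then $\delta f^+\subset Q^+$, and by~\eqref{eq:peierls},
\begin{equation}\label{eq:peierls2}
\PP(Y\subset Q\cup Q^+)\leq(2\sqrt\varepsilon)^{|Y|}.
\end{equation}
Let $s^+$ be the patched field of $(f^+,Q^+)$. The products $s_x^+s_y^+$ are functions of $(f,Q)|_\HH$.

\begin{lemma}\label{lem:fold}
The sign of $s^+$ can be chosen so that $s^+_x=s_x$ for every $x\in\HH$ that is clear for $Q\cup Q^+$. With this choice, $\PP(s_x^+\neq s_x)\leq Ce^{-c\,x\cdot u}$ for all $x\in\HH$.
\end{lemma}

\begin{proof}
Let $x,y\in\HH$ be clear for $Q\cup Q^+$, and join them by a path $\gamma\subset\HH$. Then $f(\gamma)=f^+(\gamma)$. For a cluster $Y$ of $Q\cup Q^+$, let $a$ be a filling of $(\delta f+\delta f^+)|_Y$. To prove that $s_xs_y=s_x^+s_y^+$, it is enough to show that $a(\gamma)=0$ for each $Y$.

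The cochain $a$ is closed on $\HH$. Its composition with the folding map is therefore closed on $\Z^d$, and hence exact. So $a(\gamma)$ does not depend on the choice of $\gamma\subset\HH$. From any point outside $H(Y)$, one of the two rays in the directions $\pm v$ avoids $H(Y)$. Using such rays we can choose $\gamma\subset\HH$ to avoid $H(Y)$, and then $a(\gamma)=0$.

By~\eqref{eq:poly} and~\eqref{eq:peierls2}, outside an event of probability $Ce^{-c\,x\cdot u}$, every cluster of $Q\cup Q^+$ whose hull contains $x$ lies in $\HH$, where $Q$ and $Q^+$ agree. If there is such a cluster, then $s_x=s_x^+=0$. Otherwise $x$ is clear for $Q\cup Q^+$.
\end{proof}

\begin{lemma}\label{lem:rp}
If $g\colon\Z^d\to\mathbb C$ has finite support in $\{x\cdot u\geq n\}$, where $n\geq0$, then
\[
\sum_{x,y}g(x)\overline{g(y)}\,G(x-\theta y)\geq-Ce^{-cn}\|g\|_1^2.
\]
\end{lemma}

\begin{proof}
Define $s^-$ in the same way from $\theta\HH$. Let $\Psi=\sum_{x,y}g(x)\overline{g(y)}s_x^+s^-_{\theta y}$. Reflection positivity for $\Phi=\sum_xg(x)s_x^+s_{jv}^+$ gives $\E[\Psi\,s_{jv}^+s_{jv}^-]\geq0$ for every $j\in\Z$. The sequence $s_{jv}^+s_{jv}^-$ is a stationary function of $(f,Q)$. Its mean is positive, because it equals one whenever $jv$ is clear for both $Q\cup Q^+$ and $Q\cup Q^-$. Averaging over $j$ and using ergodicity, we obtain $\E\Psi\geq0$. Now apply Lemma~\ref{lem:fold}.
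\end{proof}

\subsection{The Spectral Measure}

Write $\mathcal S_n=\{k\in\R^d:\pi2^{-n-1}\leq|k|_\infty\leq\pi2^{-n}\}$ for $n\in\Z$, and $\hat g(k)=\int g(x)e^{ik\cdot x}dx$.

\begin{lemma}\label{lem:cont}
Let $\nu$ be a measure on $\R^d\setminus\{0\}$ that is invariant under the reflections above and satisfies $\nu(\mathcal S_n)\leq C2^{|n|/2}$ for all $n$. Suppose that
\begin{equation}\label{eq:crp}
\int\hat g(k)\overline{\hat g(\theta k)}\,d\nu(k)\geq0
\end{equation}
for every $u$ and every $g\in C_c^\infty(\{x\cdot u>0\})$ of integral zero. Then $\nu=0$.
\end{lemma}

\begin{proof}
Write $k=ru+k'$ with $k'\in u^\perp$, and similarly $x=(x\cdot u)u+x'$. Let $\varphi$ be a function on $u^\perp$ with $\hat\varphi\in C_c^\infty(u^\perp\setminus\{0\})$. Inequality~\eqref{eq:crp} extends to linear combinations of the functions $\one[x\cdot u>0]e^{-y\,x\cdot u}\varphi(x')$ with $y>0$. Indeed, these can be approximated by allowed test functions for which $|\hat g(k)|$ is uniformly $O(\min\{|k|,|k|^{-1}\})$, and dominated convergence applies.

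Let $\nu_\varphi$ be the $r$-marginal of $|\hat\varphi(k')|^2\nu$, which is even. Put $P(y)=\int\frac{y}{y^2+r^2}\,d\nu_\varphi(r)$. The extended inequality says that the kernel
\[
\int\frac{d\nu_\varphi(r)}{(y-ir)(y'-ir)}=-\frac{P(y)-P(y')}{y-y'}
\]
is positive semidefinite on $(0,\infty)$. Also, $P\geq0$ and $P(y)\to0$ as $y\to\infty$. By L\"owner's theorem~\cite{Don74}, such a function has the form $P(y)=\int_{[0,\infty)}(y+\lambda)^{-1}d\sigma(\lambda)$ for a positive measure $\sigma$. An even measure is determined by $P$. So on $r>0$ the measure $\nu_\varphi$ has density
\[
\varrho(r)=\frac1\pi\int\frac{\lambda}{\lambda^2+r^2}\,d\sigma(\lambda).
\]
Thus $\varrho(r)$ is nonincreasing and $r^2\varrho(r)$ is nondecreasing. Since $\varphi$ is arbitrary, every Borel set $B\subset\{k\cdot u\geq r_0\}\setminus\R u$ with $r_0>0$ satisfies
\begin{equation}\label{eq:shift}
\Bigl(\frac{r_0}{r_0+y}\Bigr)^2\nu(B)\leq\nu(B+yu)\leq\nu(B)\qquad\text{for all }y\geq0.
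\end{equation}

Suppose that $\nu\neq0$. By symmetry, its support contains a point with $k_1>0$. If this point is on the axis $\R e_1$, then the upper bound in~\eqref{eq:shift} for $u$ parallel to $e_1-e_2$ gives a nearby point of the support off the axis. So there is a closed ball $B\subset\{k_1>0\}\setminus\R e_1$ of diameter less than one with $\nu(B)>0$.

Let $R$ be large, and let $w\in\Z^d$ satisfy $R\leq w_1\leq2R$ and $0\leq w_j\leq R/2$ for $j\geq2$. Apply the upper bound in~\eqref{eq:shift} in each direction $e_1-e_j$, and then the lower bound in the direction $e_1$. This gives
\[
\nu(B+w)\geq\nu(B+|w|_1e_1)\geq c_BR^{-2}
\]
with $c_B>0$ independent of $R$. The balls $B+w$ are disjoint, and there are at least $cR^d$ of them. Their total mass is at most $CR^{1/2}$ by hypothesis. As $d\geq3$, this is a contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:ir}}]
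Write $G(x)=\int e^{ik\cdot x}d\nu(k)$, where $\nu$ is a symmetric measure on $[-\pi,\pi]^d$ of mass at most one. Then $m^2=\nu(\{0\})$ and
\[
m^2\leq S_n\leq m^2+C\int_{k\neq0}\min\{1,(n|k|)^{-2}\}\,d\nu(k).
\]
So it suffices to show that $\nu(\mathcal S_n)\leq C2^{-n/2}$, uniformly in the parameters.

If this fails, there are spectral measures $\nu_j$ and integers $N_j\geq0$ with $2^{N_j/2}\nu_j(\mathcal S_{N_j})\to\infty$. Let $n_j$ maximize $2^{-|n-N_j|/2}\nu_j(\mathcal S_n)$. Put $\ell_j=2^{n_j}$ and $b_j=\nu_j(\mathcal S_{n_j})$. Then
\[
\nu_j(\mathcal S_{n_j+n})\leq2^{|n|/2}b_j\quad\text{for all }n,\qquad\text{and}\qquad\ell_j^{1/2}b_j\geq2^{N_j/2}\nu_j(\mathcal S_{N_j})\to\infty.
\]
In particular, $\ell_j\to\infty$. Remove the atom of $\nu_j$ at the origin, dilate by $\ell_j$, and divide by $b_j$. Along a subsequence, these measures converge vaguely on $\R^d\setminus\{0\}$ to a symmetric measure $\nu_\infty$ with $\nu_\infty(\mathcal S_n)\leq C2^{|n|/2}$ and $\nu_\infty(\mathcal S_0)\geq1$.

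Let $g$ be as in Lemma~\ref{lem:cont}, and apply Lemma~\ref{lem:rp} to $\ell_j^{-d}g(\cdot/\ell_j)$. By Poisson summation, the Fourier series of this function is $\hat g(\ell_jk)+O(\ell_j^{-1})$ on $[-\pi,\pi]^d$. Hence
\[
\int\hat g(\ell_jk)\overline{\hat g(\ell_j\theta k)}\,d\nu_j(k)\geq-O(\ell_j^{-1})=-o(b_j).
\]
The atom does not contribute, since $\hat g(0)=0$. The bounds on the shells allow us to pass to the limit, and so $\nu_\infty$ satisfies~\eqref{eq:crp}. This contradicts Lemma~\ref{lem:cont}.
\end{proof}

\section{Continuity of the Phase Transition}\label{sec:main}

Set $p=\frac12\tanh^2(\kappa_I/4)$, so that $tt'\geq2p$ whenever $\kappa,\kappa'\geq\kappa_I/2$. From now on, $\beta$ is so large that $2\varepsilon\leq\varepsilon_0(p,d)$.

\subsection{The Critical Line}

\begin{prop}\label{prop:line}
We have $\kappa_c(\beta)\geq\kappa_I$, and $\kappa_c(\beta)\to\kappa_I$ as $\beta\to\infty$.
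\end{prop}

\begin{proof}
By monotonicity in $\beta$, $\tau_{\Lambda,\Pi}$ is at most the free Ising two-point function. The lower bound now follows from Lemma~\ref{lem:G}.

Fix $\kappa>\kappa_I$, so that the free Ising two-point function is bounded below by some $b>0$. Let $\gamma$ be a path from $0$ to $x$. By~\eqref{eq:poly} and~\eqref{eq:peierls}, $G(x)-\muw(W_\gamma)\to0$ as $\beta\to\infty$. Comparing $\muw$ with the free measure in a large fixed cube gives $\liminf_\beta G(x)\geq b$. Choose $n$ with $Cn^{-1/2}<b$. Then Theorem~\ref{thm:ir} shows that $m(\beta,\kappa)>0$ for all large $\beta$.
\end{proof}

We increase $\beta_0$ so that $\kappa_c<\infty$.

\subsection{Absence of Latent Heat}

As in~\cite{ADS15}, we deduce uniqueness from the absence of long range order in a doubled system. The pairing inequality shows that frozen edges produce vertices that are connected to a sparse random set. A sprinkling argument in the spirit of~\cite{BK89,BT17} then connects such vertices to each other, and the infrared bound shows that they must be rare.

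\begin{prop}\label{prop:unique}
The point $\kappa_c$ is regular.
\end{prop}

\begin{proof}
Take regular values $\kappa_I/2\leq\kappa'<\kappa_c<\kappa$, and put $\alpha=1-t'/t$. Fix $\ell\geq1$ and $\lambda\in(0,1)$. Let $\Lambda$ be a large cube whose vertex set is partitioned into translates of $\Lambda_\ell$, called \emph{blocks}. Let $\Pi$ be its set of plaquettes. By~\eqref{eq:switch}, the restriction of $\w$ to $\{\partial D=0\}$ is a probability measure. We will bound the expected number of frozen edges under it. Put $V=D\setminus\omega$. Since $N$ is increasing in $\omega$, we have $\E|V|\leq\alpha|E|$.

\emph{Step 1: two comparison configurations.} Divide $E$ into $d4^d$ classes, according to the direction of an edge $e$ and the residue modulo $4$ of its lower endpoint $e^-$. Fix a class, condition on $(D,V)$, and let $F_1$ be the part of $D\setminus V$ in that class. For a cochain $a$, set
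\[
\tilde a=a+\sum_{e\in F_1}a(e)\,\delta\one_{e^-},\qquad\text{and let}\qquad\cB(Y)=\{\tilde a:a\in\cA_D(Y)\}.
\]
This is a system of constraints. Each $\tilde a$ vanishes on the edges of $F_1$. For $a\in\cA_D(Y)$, it agrees with $a$ on every chain with no boundary point within distance $1$ of $H(Y)$, and in particular on cycles.

In the \emph{lower configuration}, the open edges are $D\setminus V$ and a Bernoulli$(p)$ subset of $E\setminus D$, and each polymer $Y\subset\Pi$ is active independently with probability $2\varepsilon^{|Y|}$. The \emph{upper configuration} is obtained by sprinkling: open each edge of $E\setminus D$ with probability $p$, and deactivate each polymer with probability $1/2$. Let $\cU_0\subset\cU_1$ be the spaces of boundaries of open admissible chains in these two configurations. By (D1), we can couple them with $(\omega,\cY)$ so that the latter has more open edges and fewer polymers than both.

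Independently, let $F$ be a Bernoulli$(\lambda)$ subset of $F_1$, and put $M=\{e^-:e\in F\}$. For $e\in F_1$, call $x=e^-$ \emph{anchored} if
\[
x\in\cU_0+\Span(M\setminus\{x\}).
\]

\emph{Step 2: frozen edges produce anchored vertices.} Given $F$, apply Proposition~\ref{prop:lattice} to $D\setminus F$, whose boundary consists of the $2|F|$ endpoints of $F$. Then close the edges of $V$, which lowers the dimension by at most $|V|$. We obtain a space $U\subset\Z_2^{\partial F}$, formed by boundaries of admissible chains that are open in the lower configuration and avoid $F$, with $\E\dim U\geq\E|F|-|V|$.

Consider the linear map $U\to\Z_2^M$ that sends both endpoints of each $e\in F$ to $e^-$. An element of its kernel has the form $\partial\xi=\partial F'$ with $F'\subset F$. Then $\xi+F'$ is an admissible cycle, so no edge of $F'$ is frozen. An element of its image is obtained by adding edges of $F$ to $\xi$ and taking the boundary. So it lies in $\cU_0$, and all of its vertices are anchored. Therefore
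\[
\dim U\leq|F|-\#\{\text{frozen edges in }F\}+\#\{\text{anchored vertices in }M\}.
\]
The event that $e$ is frozen is independent of the event $e\in F$, and so is the event that $e^-$ is anchored. Taking expectations and dividing by $\lambda$ gives
\begin{equation}\label{eq:anch}
\E\,\#\{\text{frozen edges in }F_1\}\leq\E\,\#\{\text{anchored vertices}\}+|V|/\lambda.
\end{equation}

Call a vertex \emph{safe} if no polymer that is active in the lower configuration has its hull within distance $1$ of it. This has probability at least $1/2$. Both safety and anchoring are preserved by deactivating polymers. By the Harris inequality, the expected number of anchored vertices is at most twice the expected number of safe anchored vertices.

\emph{Step 3: nearby anchored vertices are connected.} Call a block \emph{good} if it contains no edge of $V$ and if, in the lower configuration, every active polymer whose hull is within distance $2$ of it has at most $\ell$ plaquettes. By~\eqref{eq:poly}, the second condition fails with probability at most $Ce^{-\ell}$.

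Condition on the lower configuration and on $F$. Consider the pairs of distinct anchored vertices $x,y$ that lie in a common good block. Call such a pair \emph{joined} if the sprinkling opens all edges of $E\setminus D$ in its block and deactivates all active polymers whose hulls are within distance $2$ of the block. This has probability at least $c_\ell>0$, and implies that $x+y\in\cU_1$. Divide the pairs into $C_\ell$ families so that, within a family, the blocks are far enough apart for these events to be independent.

Examine the pairs of one family in turn. Let $\mathcal V$ be the span of $\cU_0$ and the joined pairs found so far. Then
\[
\cU_0\subset\mathcal V\subset\cU_1\cap(\cU_0+\Span M).
\]
Each time we meet a pair with $x+y\notin\mathcal V$, the dimension of $\mathcal V$ increases with conditional probability at least $c_\ell$. It can increase at most $|M|$ times. Hence the expected number of pairs, over all families, with $x+y\notin\cU_1$ is at most $C_\ell|M|$.

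\emph{Step 4: the infrared bound.} Now average over $(D,V)$ as well. If $x$ and $y$ are safe and $x+y\in\cU_1$, then $x+y\in\cU$ and $\cK_{\{x,y\}}$ occurs. By~\eqref{eq:switch} and Lemma~\ref{lem:G}, this has probability at most $\tau'_{\Lambda,\Pi}(x,y)$, the two-point function at $\kappa'$.

Let $n_B$ be the number of safe anchored vertices in the block $B$, and let $\varrho=|\Lambda|^{-1}\E\sum_Bn_B$. By the Cauchy--Schwarz inequality and Step 3,
\[
\varrho^2\leq\frac{\E\sum_Bn_B^2}{|\Lambda||\Lambda_\ell|}\leq\frac{1}{|\Lambda||\Lambda_\ell|}\sum_B\sum_{x,y\in B}\tau'_{\Lambda,\Pi}(x,y)+Ce^{-\ell}+C_\ell(\alpha+\lambda).
\]
We have $m(\beta,\kappa')=0$. So by Lemma~\ref{lem:G} and Theorem~\ref{thm:ir}, the first term on the right is at most $C\ell^{-1/2}$ in the limit $\Lambda\uparrow\Z^d$.

Sum~\eqref{eq:anch} over the classes and add the edges of $V$. Using~\eqref{eq:frozen} with $A=\emptyset$, together with~\eqref{eq:energy}, we obtain in this limit
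\[
\frac{t\,(\muw_{\beta,\kappa}(W_e)-t)}{1-t^2}-\frac{t'(\muf_{\beta,\kappa'}(W_e)-t')}{1-t'^2}\leq C\bigl(\ell^{-1/2}+C_\ell(\alpha+\lambda)\bigr)^{1/2}+\frac{C\alpha}{\lambda}.
\]
By monotonicity, the inequality remains true when both expectations are taken at $\kappa_c$. Let $\kappa,\kappa'\to\kappa_c$, then $\lambda\to0$, and finally $\ell\to\infty$. This gives $\muw_{\beta,\kappa_c}(W_e)\leq\muf_{\beta,\kappa_c}(W_e)$, and Lemma~\ref{lem:regular} concludes the proof.
\end{proof}

\subsection{Divergence of the Susceptibility}

With four terminals, the pairing inequality yields a form of the Lebowitz inequality~\cite{Leb74}. We integrate it as in the argument of Glimm and Jaffe~\cite{GJ74}.

\begin{prop}\label{prop:chi}
For $\kappa<\kappa_c$ we have $\chi\geq c/(\kappa_c-\kappa)$.
\end{prop}

\begin{proof}
Since $\chi\geq G(0)\geq1/2$, we may assume that $\kappa>\kappa_I/2$. Fix $\Lambda$ and $\Pi$, and write $\tau=\tau_{\Lambda,\Pi}$. For $x\neq y$, put $A=\{x,y\}$ and $\hat\tau(t,t')=\E^{t,t'}[s_A;\cK_A]$. This is the probability of $\cC_A\cap\cK_A$. By positive association, $\tau(x,y)/2\leq\hat\tau(t,t)\leq\tau(x,y)$. On the diagonal $t=t'$ we have
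\[
\frac{d}{dt}\hat\tau(t,t)=(\partial_t-\partial_{t'})\hat\tau+2\,\partial_{t'}\hat\tau,
\]
and we bound the two terms separately.

\emph{The first term.} At $t=t'$, the left side of~\eqref{eq:frozen} is $t(\partial_t-\partial_{t'})\hat\tau$, and $D\subset\omega$. An edge that touches $A$ contributes at most $\tau(x,y)$ to the right side. Let $e=\{u,v\}$ be disjoint from $A$. Condition on $\cK_A$ and on $D$, where $\partial D=A$ and $e\in D$. Replace each constraint $a$ by $a+a(e)\,\delta\one_u$, which annihilates both $e$ and $D$. Let $U$ be the space of subsets of $\{x,y,u,v\}$ that bound a chain in $\omega\setminus\{e\}$ satisfying the new constraints.

By (D1) and Proposition~\ref{prop:lattice} with $F=\{e\}$, the conditional mean of $\dim U$ is at least $2$. The space $U$ consists of even sets and contains $x+y+u+v$. The edge $e$ is frozen exactly when $u+v\notin U$. Checking the cases $\dim U=1,2,3$ gives
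\[
\one[e\text{ is frozen}]+\dim U-2\leq\one[x+u\in U]+\one[x+v\in U].
\]
On $\cK_{\{u,v\}}$ the new constraints equal the old ones. By (D2) and~\eqref{eq:switch}, the contribution of $e$ is therefore at most $2\tau(x,u)\tau(u,y)+2\tau(x,v)\tau(v,y)$. Hence
\[
(\partial_t-\partial_{t'})\hat\tau\leq C\sum_{u\in\Lambda}\tau(x,u)\tau(u,y).
\]

\emph{The second term.} Let $J$ be the number of polymers $Y\subset Q\cup Q'$ whose hulls meet $A$. Then $\one_{\cK_A}+J=\max\{J,1\}$ is increasing in $Q'$, so its mean given the first sample is nonincreasing in $t'$. Thus $\partial_{t'}\hat\tau\leq-\partial_{t'}\E^{t,t'}[J;\cC_A]$. Define
\[
b_x(t)=\sum_{Y\subset\Pi:\ x\in H(Y)}\ \sum_{X\subset Y}\varepsilon^{|Y\setminus X|}\,\PP_{\Lambda,\Pi}(X\subset Q).
\]
Each term is nonincreasing in $t$, and $0\leq b_x\leq1$ by~\eqref{eq:poly}. Decompose the event $Y\subset Q\cup Q'$ according to $X=Y\setminus Q$. By positive association, $\PP_{\Lambda,\Pi}(\cC_A,\ Y\setminus X\subset Q)\leq\varepsilon^{|Y\setminus X|}\tau(x,y)$. It follows that
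\[
2\,\partial_{t'}\hat\tau\leq-2\tau(x,y)\frac{d}{dt}(b_x+b_y)\leq-4\hat\tau\,\frac{d}{dt}(b_x+b_y).
\]

\emph{Integration.} Set $\tilde\tau(x,y)=\hat\tau(t,t)e^{4(b_x+b_y)}$ and $\tilde\tau(x,x)=1$. Then $c\tau\leq\tilde\tau\leq C\tau$, and the two bounds give
\[
\frac{d}{dt}\tilde\tau(x,y)\leq C\sum_u\tilde\tau(x,u)\tilde\tau(u,y).
\]
So the Lipschitz function $\tilde\chi=\max_x\sum_y\tilde\tau(x,y)$ satisfies $\tilde\chi'\leq C\tilde\chi^2$ almost everywhere. For regular values $\kappa_I/2<\kappa_1<\kappa_c<\kappa_2$, we obtain
\[
1/\tilde\chi(\kappa_1)\leq1/\tilde\chi(\kappa_2)+C(\kappa_2-\kappa_1).
\]
Let first $\Pi$ and then $\Lambda$ grow. By Lemma~\ref{lem:G}, $\limsup\tilde\chi(\kappa_1)\leq C\chi(\kappa_1)$. Also $\tilde\chi(\kappa_2)\to\infty$, because $m(\beta,\kappa_2)>0$. Letting $\kappa_2\downarrow\kappa_c$ proves the claim at regular points, and the general case follows by monotonicity.
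\end{proof}

\subsection{The Mass Gap}

\begin{prop}\label{prop:gap}
If $m=0$ and $\Delta>0$, then $\chi\leq C\min\{\Delta,1\}^{-d}$.
\end{prop}

\begin{proof}
By reflection positivity, translation by $e_1$ acts as a self-adjoint contraction on the associated Hilbert space, in which local functions are dense. By the spectral theorem, its norm on the orthogonal complement of the constants is at most $e^{-\Delta}$. So two functions bounded by one, which depend on $f$ in $\{x_1\leq i\}$ and in $\{x_1\geq i+n\}$ respectively, have covariance at most $e^{-\Delta n}$ for $n\geq1$. The same holds for functions of $(f,Q)$, since the plaquettes are independent given $f$.

Let $x_1=|x|_\infty=n\geq3$, and let $y=je_2$ with $j\neq0$. Apply Lemma~\ref{lem:fold} to the mirrors with first coordinates $\lfloor n/3\rfloor$ and $\lceil2n/3\rceil$. It approximates $s_0s_y$ and $s_xs_{x+y}$ by functions of the two outer half-spaces, with an error at most $Ce^{-cn}$ that is uniform in $j$. By Lemma~\ref{lem:G}(3),
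\[
G(x)^2\leq\E[s_0s_ys_xs_{x+y}]\leq G(y)^2+e^{-\Delta n/3}+Ce^{-cn}.
\]
We have $\inf_{j\neq0}G(je_2)=0$. Otherwise, symmetry and Lemma~\ref{lem:G}(3) would bound $G$ below on all of $\Z^d$, contradicting $m=0$. Hence $G(x)\leq C\exp(-c\min\{\Delta,1\}|x|_\infty)$ for all $x$, and we sum over $x$.
\end{proof}

\subsection{Proofs of the Main Results}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
The statements about the location of $\kappa_c$ are Proposition~\ref{prop:line}. Part (1) follows from Proposition~\ref{prop:unique} and Lemma~\ref{lem:regular}.

Since $\kappa_c$ is regular, each $S_n$ is continuous at $\kappa_c$ by Lemma~\ref{lem:G}. For $\kappa<\kappa_c$, Theorem~\ref{thm:ir} gives $S_n\leq Cn^{-1/2}$. As $m^2\leq S_n$, it follows that
\[
m(\beta,\kappa_c)^2\leq\lim_{\kappa\downarrow\kappa_c}m(\beta,\kappa)^2\leq S_n(\beta,\kappa_c)\leq Cn^{-1/2}
\]
for every $n$. This proves part (2).

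Proposition~\ref{prop:chi} and monotonicity give the claims about $\chi$ in part (3). Since $m=0$ for all $\kappa\leq\kappa_c$, the claims about $\Delta$ follow from Proposition~\ref{prop:gap}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:dual}}]
By duality (\cite{Weg71}; see also~\cite[Theorem 15]{EFS26}), the pressures at $(\beta,\kappa)$ and $(\beta^\bullet,\kappa^\bullet)$ differ by an analytic function. If $\kappa$ is small, then $\beta^\bullet\geq\beta_0$. The map $\beta\mapsto\kappa^\bullet$ is a decreasing diffeomorphism of $(0,\infty)$. Define $\beta_c(\kappa)$ by $\kappa^\bullet=\kappa_c(\beta^\bullet)$, and apply Theorem~\ref{thm:main}. As $\kappa\to0$, this value tends to the dual of $\kappa_I$, which is the critical point of the pure gauge theory.
\end{proof}

\end{document}
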